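\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}\def\N{\mathbb{N}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\HH{\mathbb{H}}
\def\dd{\bm{d}}\def\1{\mathbf{1}}\def\cF{\mathcal{F}}\def\cU{\mathcal{U}}\def\cW{\mathcal{W}}
\def\cM{\mathcal{M}}\def\cI{\mathcal{I}}\def\cT{\mathcal{T}}\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\supp}{supp}

\title{Freezing and Poisson--Dirichlet peaks for the Parabolic Anderson model in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
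\maketitle

\begin{abstract}
\noindent We determine the typical long time behavior of the parabolic Anderson model on the universal cover of a closed negatively curved manifold, for Gaussian noise that is white in time and of finite range in space. At every temperature the logarithm of the total mass has fluctuations of order one, and its growth rate is given by an exact variational formula. At low temperature the moment Lyapunov exponents are linear up to the unique minimizer $\zeta\in(0,1)$ of that formula. On hyperbolic space, throughout the low temperature phase, we show that at most times the normalized solution consists of infinitely many localized peaks whose masses have the Poisson--Dirichlet law with parameter $\zeta$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d\geq2$ with negative sectional curvature, and let $X$ be its universal cover. The main example is the hyperbolic space $\HH^d$ of curvature $-1$, which has closed quotients in every dimension. On $X$ we study the parabolic Anderson model (PAM)
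\begin{equation}\label{pam}
\begin{cases}
\partial_tu(t,x)=\frac12\Delta u(t,x)+\beta u(t,x)\dot W(t,x),& t>0,\ x\in X,\\
u(0,\cdot)=\mu .
\end{cases}
\end{equation}
The inverse temperature is $\beta>0$, and $\mu$ is a compactly supported probability measure, such as a Dirac mass. The noise is
\[
\dot W(t,x)=\int_X\phi(\dd(x,z))\,\xi(t,z)\,m(dz),
\]
where $\xi$ is space--time white noise, $m$ is the volume, and $\phi\geq0$ is a nonzero continuous function supported in $[0,1]$. Solutions are taken in the mild It\^o--Walsh sense. We write $u_t$ for the measure $u(t,x)m(dx)$, $|u_t|$ for its total mass, and $\rho_t=u_t/|u_t|$. Thus $|u_t|$ is the partition function of a Brownian directed polymer, and $\rho_t$ is the law of its endpoint.

\medskip
The PAM is the standard model of intermittency: its solution is expected to gather into tall, isolated peaks \cite{CM94}. A recent line of work asks how this depends on the geometry of the space. Chen, Neel and Ouyang \cite{CNO26} solved the equation from measure data on every compact manifold and proved exponential moment bounds, which they offer as evidence for intermittency. There are also moment bounds on Cartan--Hadamard manifolds \cite{BCO24}, a phase transition for the second moment on $\HH^d$ \cite{GO25}, and Lyapunov exponents of all orders $p\geq1$ on spaces with sub-Gaussian heat kernels \cite{BCCK26}; see \cite{Tin26} for a survey. High moments, however, are carried by very unlikely realizations of the noise. These results leave open what the peaks of a typical solution look like.

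\medskip
Two pictures are available from other settings. In flat space, the favorite region conjecture predicts a single peak at low temperature. Bates and Chatterjee \cite{BC20} proved that lattice polymers are asymptotically purely atomic along most times, and Br\"oker and Mukherjee \cite{BM19} treated \eqref{pam} on $\R^d$. Das and Zhu \cite{DZ22} proved the conjecture for white noise on the line, where $\log|u_t|$ fluctuates on the scale $t^{1/3}$. On a tree, Derrida and Spohn \cite{DS88} found a different behavior. The free energy freezes at a critical temperature, its fluctuations stay bounded, and the mass splits according to a Poisson--Dirichlet law; see \cite{KP76,BPP93,BRV12} for proofs. Those proofs rely on the fact that paths which separate never meet again. This fails on a manifold, and also for random walks on the graphs whose weak and strong disorder phases are studied in \cite{CSZ21}.

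\medskip
We show that negative curvature nevertheless produces the Derrida--Spohn picture. Let $\Gamma=\pi_1(M)$ act on $X$ with Dirichlet fundamental domain $Q$. For $0<p\leq1$ set
\[
\gamma(p)=\lim_{t\to\infty}\frac1t\log\E|u_t|^p,\qquad
\Lambda(p)=\lim_{t\to\infty}\frac1t\log\E\sum_{g\in\Gamma}u_t(gQ)^p .
\]
Both limits exist, are convex in $p$, do not depend on $\mu$, and vanish at $p=1$.

\begin{theorem}\label{thm1}
The following hold for every $\beta>0$.
\begin{enumerate}
\item[(i)] There are $c,C>0$ such that, for all $t,y\geq0$,
\[
\P\big(\big|\log|u_t|-\E\log|u_t|\big|\geq y\big)\leq Ce^{-cy}.
\]
\item[(ii)] The limit $F=\lim_{t\to\infty}t^{-1}\log|u_t|$ exists almost surely, and
\[
F=\min_{0<p\leq1}\frac{\Lambda(p)}{p}.
\]
In particular $F<0$ if and only if $\Lambda'(1-)>0$.
\item[(iii)] If $F<0$, the minimum is attained at a single point $\zeta\in(0,1)$, and
\[
\gamma(p)=pF\quad(0<p\leq\zeta),\qquad \gamma(p)=\Lambda(p)>pF\quad(\zeta<p\leq1).
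\]
\end{enumerate}
\end{theorem}

The inequality $F\leq\Lambda(p)/p$ is the fractional moment bound, as in Comets and Vargas \cite{CV06}. The point of (ii) is that it is attained, although the polymer has exponentially many cells to choose from and its paths can merge. By (iii), the model is not intermittent in the sense of moments below the order $\zeta$. There is $\beta_c\in(0,\infty)$ with $F=0$ for $\beta<\beta_c$ and $F<0$ for $\beta>\beta_c$ (Remark \ref{rem:bc}). The formula also gives the Lyapunov exponent of large compact manifolds.

\begin{corollary}\label{cor}
Let $M_n$ be finite covers of $M$ whose injectivity radii tend to infinity, and let $u^{(n)}$ solve \eqref{pam} on $M_n$ with the same $\phi$ and $\beta$. The upper and lower limits of $t^{-1}\E\log|u^{(n)}_t|$ as $t\to\infty$ both converge to $F$ as $n\to\infty$.
\end{corollary}

Our second theorem describes the peaks. For a partition $\mathcal P$ of $\{1,\dots,n\}$ into blocks of sizes $n_1,\dots,n_k$, let
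\[
\mathsf P_\zeta(\mathcal P)=\frac{\zeta^{k-1}(k-1)!}{(n-1)!}\prod_{i=1}^k\prod_{l=1}^{n_i-1}(l-\zeta).
\]
This is the law of the partition formed by $n$ independent samples from the Poisson--Dirichlet weights with parameter $\zeta$. These weights are the points of a Poisson process of intensity $x^{-1-\zeta}dx$, divided by their sum \cite{Pit06}.

\begin{theorem}\label{thm2}
Let $X=\HH^d$ and $F<0$. Let $\mathsf P_{t,K}(\mathcal P)$ be the probability, averaged over the noise, that independent samples $x_1,\dots,x_n$ from $\rho_t$ satisfy $\dd(x_a,x_b)\leq K$ exactly when $a$ and $b$ lie in the same block of $\mathcal P$. Then, for every $n$ and $\mathcal P$,
\[
\lim_{K\to\infty}\limsup_{T\to\infty}\frac1T\sum_{t=1}^T\big|\mathsf P_{t,K}(\mathcal P)-\mathsf P_\zeta(\mathcal P)\big|=0 .
\]
\end{theorem}

In words, at most times all of the mass lies in peaks of tight width, the distances between peaks diverge, and their masses are Poisson--Dirichlet. Two samples fall in the same peak with probability $1-\zeta$. Hence the analogue of the favorite region conjecture is false on $\HH^d$ at every temperature with $F<0$. The proofs have four ingredients.
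\begin{itemize}
\item[(1)] The rapid decay property of $\Gamma$ replaces the independence of subtrees. In second moment estimates, translates of a functional of the noise behave like independent variables, up to a polynomial factor. That such functionals obey the spectral bounds of the regular representation is a known principle; see \cite{BSV15}. Our proof of tightness is in the spirit of \cite{DH91,BZ12}.
\item[(2)] The minimizer is shown to be unique by planting rare high peaks. This adapts an idea used by Junk and Lacoin \cite{JL24} to compare strong and very strong disorder on $\mathbb Z^d$.
\item[(3)] A renewal argument shows that the polymer escapes at positive speed, however strong the disorder. It therefore follows the geodesic from the origin to its endpoint.
\item[(4)] We integrate by parts in a tube around this geodesic, averaging over many scales as in \cite{NP95}. This gives Ghirlanda--Guerra identities \cite{GG98} for the peaks, with no perturbation of the model and no differentiability assumption. Such identities lead to Poisson--Dirichlet laws for log-correlated fields in \cite{AZ14}.
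\end{itemize}

\begin{remark}
The proof of Theorem \ref{thm1} uses only that $\Gamma$ has exponential growth and rapid decay. Theorem \ref{thm2} also uses the isotropy of $\HH^d$. We do not prove it in variable curvature or without the time average, and we do not treat the singular covariances of \cite{CNO26}.
\end{remark}

Section 2 contains the basic estimates. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section 3, and Theorem \ref{thm2} in Section 4.

\subsection{Notations}
\begin{itemize}
\item Positive constants $c,C$ may change from line to line. They depend on $M,\phi,\beta$, on a compact set containing $\supp\mu$ and, unless stated otherwise, on the moment exponents in use.
\item The center of $Q$ is $o$, and $e$ is the identity of $\Gamma$. We put $|g|=\dd(o,go)$ and $\Gamma_r=\{g:|g|\leq r\}$. The sets $Q_g=gQ$ are called cells, and $m_g$ is the normalized volume on $Q_g$.
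\item For a finite measure $\nu$, $\|\nu\|_p^p=\sum_g\nu(Q_g)^p$, $\|\nu\|_\infty=\max_g\nu(Q_g)$ and $|\nu|=\nu(X)$.
\item $P_t$ is the heat semigroup, $Y$ is Brownian motion with law $\mathbf P$ and expectation $\mathbf E$, and $\cF_t$ is the filtration of $\xi$.
\item $f(t)=\E\log|u_t|$.
\end{itemize}

\section{Preliminaries}

\subsection{Heat kernel bounds and gluing}
Since $X$ has bounded geometry, the estimates of \cite{LY86,CY81} and Laplacian comparison give, for $t\geq1$,
\begin{equation}\label{hk}
e^{-C(t+\dd(x,y)^2/t)}\leq P_t(x,y)\leq e^{Ct-\dd(x,y)^2/(Ct)},\qquad
\mathbf P_x\Big(\sup_{s\leq t}\dd(x,Y_s)\geq r\Big)\leq e^{Ct-r^2/(Ct)} .
\end{equation}
The covariance $G(x,y)=\int\phi(\dd(x,z))\phi(\dd(y,z))m(dz)$ is bounded. For $Y$ started from $\nu$ at time $s$, define
\[
H_{s,t}(Y)=\beta\int_s^t\!\!\int_X\phi(\dd(Y_r,z))\xi(dr,dz)-\frac{\beta^2}2\int_s^tG(Y_r,Y_r)dr,\qquad
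\nu Z_{s,t}(A)=\mathbf E_\nu\big[e^{H_{s,t}};Y_t\in A\big],
\]
and $Z_t=Z_{0,t}$. The Feynman--Kac formula reads $u_t=\mu Z_t$. We have $Z_{r,s}Z_{s,t}=Z_{r,t}$, $\E\,\nu Z_t=\nu P_t$ and $\E[\nu Z_t(A)^2]\leq e^{Ct}\nu P_t(A)^2$.

If $\Pi$ is a probability measure on paths that is independent of the noise in $[s,t]$, Jensen's inequality gives
\begin{equation}\label{strip}
\log\int e^{H_{s,t}}d\Pi\geq\int H_{s,t}\,d\Pi .
\end{equation}
Given $\Pi$, the right side is Gaussian with mean at least $-C(t-s)$ and variance at most $C(t-s)$. Consequently $e^{-C(t-s)}\leq\E(\int e^{H_{s,t}}d\Pi)^p\leq1$, uniformly in $p\in(0,1]$.

\begin{lemma}\label{glue}
Let $p\in(0,1]$ and $\Psi(\nu)=\sum_i(\int\psi_i\,d\nu)^p$, where the functions $\psi_i\geq0$ may be random but are independent of the noise in $[0,1]$. With constants independent of $p$,
\[
c\,\E\Psi\Big(\sum_g\nu(Q_g)m_g\Big)\leq\E\Psi(\nu Z_1)\leq C\sum_{g,g'}\nu(Q_g)^pe^{-cp|g^{-1}g'|^2}\,\E\Psi(m_{g'}).
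\]
\end{lemma}

\begin{proof}
By \eqref{strip}, $\E\Psi(\nu Z_1)$ lies between $c\,\E\Psi(\nu P_1)$ and $\E\Psi(\nu P_1)$. By \eqref{hk},
\[
c\sum_g\nu(Q_g)m_g\leq\nu P_1\leq C\sum_{g,g'}\nu(Q_g)e^{-c|g^{-1}g'|^2}m_{g'}.
\]
Finally, $\Psi$ is increasing, subadditive and $p$-homogeneous.
\end{proof}

We use $v_t=m_eZ_t$ as a reference solution and put
\[
z_p(t)=\E|v_t|^p,\qquad b_p(t)=\E\|v_t\|_p^p,\qquad b_p(t;r)=\sum_{g\in\Gamma_r}\E\,v_t(Q_g)^p .
\]
As $|v_t|$ is a martingale, $z_p$ is nonincreasing, and $z_p(t+1)\geq cz_p(t)$ by \eqref{strip}. Lemma \ref{glue} and the concavity of $x^p$ give
\begin{gather}
\E\|\nu Z_{t+1}\|_p^p\leq C\|\nu\|_p^p\,b_p(t),\qquad c\,z_p(s)z_p(t)\leq z_p(s+1+t)\leq C\,b_p(s)z_p(t),\label{mult}\\
c\,z_p(t)\leq\E|u_t|^p\leq Cz_p(t),\qquad c\,b_p(t)\leq\E\|u_{t+1}\|_p^p\leq Cb_p(t).\label{init}
\end{gather}
The lower constant in \eqref{mult} does not depend on $p$. By Fekete's lemma, $\gamma$ and $\Lambda$ exist, and
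\begin{equation}\label{fek}
\gamma(p)=\sup_t\frac{\log(cz_p(t))}{t+1},\qquad b_p(t)\geq ce^{\Lambda(p)t}.
\end{equation}
They are convex by H\"older's inequality, and $\gamma\leq\Lambda$. By Jensen's inequality and \eqref{hk}, the cells with $|g|>t^2$ contribute at most $Ce^{-ct^3}$ to $b_p(t)$. Hence
\begin{equation}\label{trunc}
b_p(t;t^2)\geq b_p(t)/2\qquad\text{for large }t.
\end{equation}

\subsection{Rapid decay}
The group $\Gamma$ has exponential growth, $|\Gamma_r|\geq ce^{cr}$ \cite{Mil68}. Being word hyperbolic, it also has the rapid decay property \cite{Jol90,dlH88}: there is $D_0$ such that
\begin{equation}\label{RD}
\|w*w'\|_{\ell^2}\leq C(1+r)^{D_0}\|w\|_{\ell^2}\|w'\|_{\ell^2}\qquad\text{whenever }\supp w\subset\Gamma_r .
\end{equation}
The same holds for $w'*w$, by inversion. We put $D=2D_0$.

\begin{lemma}\label{rd}
Let $a:\Gamma\to[0,\infty)$ be finitely supported.
\begin{enumerate}
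\item[(i)] Let $V_g$, $g\in\Gamma$, be the translates of a nonzero integrable functional $V_e\geq0$ of $\xi$. Suppose that $\supp a\subset\Gamma_r$, or that $V_e$ depends only on the noise in $\R\times B(o,r)$. Then $\Var\sum_g\sqrt{a_gV_g}\leq C(1+r)^D\|a\|_{\ell^1}\E V_e$, and
\[
\E\max_ga_gV_g\geq\frac{c\,\|a\|_{\ell^1}\E V_e}{(1+r)^D+|\supp a|\,(\E\sqrt{V_e})^2/\E V_e}.
\]
\item[(ii)] Let $V_{g,g'}\geq0$ be the translate by $g$ of $V_{e,g^{-1}g'}$, with $\E\sum_{g'}V_{e,g'}<\infty$. If $\supp a\subset\Gamma_r$, then
\[
\E\sum_{g'}\max_ga_gV_{g,g'}\geq c(1+r)^{-D}\|a\|_{\ell^1}\,\E\sum_{g'}V_{e,g'} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Gamma$ acts freely on a measure space, preserving the measure and with a measurable fundamental domain, then its representation on $L^2$ is a multiple of the regular one. So \eqref{RD} bounds the norm of the operator $\sum_gw_gg$. This applies to $(\R\times X)^n$ for $n\geq1$, hence to each nonconstant Wiener chaos, hence to all centered functionals of $\xi$. Taking $w=\sqrt a$ proves the variance bound in the first case.

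In the second case let $\Phi_g=\sqrt{V_g}$ and $w_g=\Cov(\Phi_e,\Phi_g)$, so that $\supp w\subset\Gamma_{2r}$. Then
\[
\|w\|_{\ell^2}^2=\Cov\Big(\Phi_e,\sum_gw_g\Phi_g\Big)\leq C(1+r)^{D_0}\|w\|_{\ell^2}\E V_e .
\]
The variance to be bounded equals $\langle\sqrt a,\sqrt a*w\rangle$, and \eqref{RD} applies again.

Now let $S=\sum_g\sqrt{a_gV_g}$. Since $\sum_ga_gV_g\leq S\,(\max_ga_gV_g)^{1/2}$, the Cauchy--Schwarz inequality gives
\[
(\|a\|_{\ell^1}\E V_e)^2\leq\E S^2\cdot\E\max_ga_gV_g .
\]
Also $(\E S)^2\leq|\supp a|\,\|a\|_{\ell^1}(\E\sqrt{V_e})^2$, which proves (i). For (ii) repeat this argument on $\Omega\times\Gamma$, where $\Omega$ is the probability space. The diagonal action is free there, so no centering is needed.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Bounded fluctuations}
Let $R_p(t)=z_{p/2}(t)^2/z_p(t)\in(0,1]$. This ratio is small when the $p$-th moment is carried by a rare event. In that case the upper bound on $z_p$ in \eqref{mult} can nearly be reversed.

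\begin{lemma}\label{gap}
There is $c_0>0$ such that, for all $p\in(0,1]$ and $r,s,t\geq0$,
\[
z_p(s+1+t)\geq\frac{c_0\,b_p(s;r)\,z_p(t)}{(1+r)^D+|\Gamma_r|R_p(t)} .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{glue}, the left side is at least $c\,\E\max_{g\in\Gamma_r}a_gV_g$, where $a_g=v_s(Q_g)^p$ and $V_g=|m_gZ_{s+1,s+1+t}|^p$. Apply Lemma \ref{rd}(i) conditionally on $\cF_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(i)]
Fix $r$ with $(1+r)^D\leq c_0|\Gamma_r|/4$. Since $b_p(1;r)\to|\Gamma_r|$ as $p\downarrow0$, we can fix $p_*$ with $b_{p_*}(1;r)\geq|\Gamma_r|/2$. As $z_{p_*}$ is nonincreasing, Lemma \ref{gap} with $s=1$ gives $R_{p_*}(t)\geq c_0/4$ for all $t$. Put $L(t)=p_*^{-1}\log z_{p_*}(t)\leq0$. The Paley--Zygmund inequality, Markov's inequality and \eqref{init} give
\[
\P\big(|v_t|\geq ce^{L(t)}\big)\geq c,\qquad \P\big(\log|u_t|\geq L(t)+y\big)\leq Ce^{-p_*y}.
\]

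For the lower tail, let now $1\leq r\leq t$. The number of $g\in\Gamma_r$ with $|m_gZ_{r,t}|\geq ce^{L(t-r)}$ has mean at least $c|\Gamma_r|$. By Lemma \ref{rd}(i) its variance is at most $C(1+r)^D|\Gamma_r|$. So, outside an event of probability $Ce^{-cr}$, there is such a $g$, and it can be chosen independently of $\cF_r$. We have $\mu P_r\geq e^{-Cr}m_g$ and $L(t-r)\geq L(t)$. Thus \eqref{strip} on $[0,r]$ gives
\[
\P\big(\log|u_t|\leq L(t)-Cr\big)\leq Ce^{-cr}.
\]
For $r>t$ this follows from \eqref{strip} on $[0,t]$. The two tail bounds show that $f(t)=L(t)+O(1)$, and they prove (i).
\end{proof}

Set $F=\gamma(p_*)/p_*$. From $f=L+O(1)$ and \eqref{mult} we obtain
\begin{equation}\label{fsuper}
f(t)/t\to F,\qquad f(s+t)\geq f(s)+f(t)-C .
\end{equation}
By It\^o's formula, $\log|u_t|$ has bounded drift and bounded rate of quadratic variation. Part (i) and the Borel--Cantelli lemma therefore give $t^{-1}\log|u_t|\to F$ almost surely.

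\subsection{The variational formula}

\begin{proof}[Proof of Theorem \ref{thm1}(ii)]
By Jensen's inequality, $\gamma(p)/p$ is nondecreasing and at least $F$. By \eqref{fek}, $\gamma$ is lower semicontinuous. Hence $\{p\leq1:\gamma(p)=pF\}$ is an interval $(0,\zeta]$ with $\zeta\geq p_*$, and $\zeta=1$ exactly when $F=0$.

Let $\zeta<p\leq1$. Then $\gamma(p)>2\gamma(p/2)$, since otherwise the convex function $\gamma$ would be linear on $(0,p]$. So $R_p(t)\to0$. For fixed large $s$ and all large $t$, Lemma \ref{gap} and \eqref{trunc} give
\[
z_p(s+1+t)\geq cs^{-2D}b_p(s)z_p(t).
\]
Iterating, and then letting $s\to\infty$, yields $\gamma(p)\geq\Lambda(p)$. Thus $\Lambda(p)=\gamma(p)>pF$ on $(\zeta,1]$.

If $\zeta<1$, continuity gives $\Lambda(\zeta)=\zeta F$. This is also true if $\zeta=1$. Since $\Lambda(p)\geq\gamma(p)\geq pF$ for all $p$, the formula follows. The criterion for $F<0$ follows from convexity and $\Lambda(1)=0$.
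\end{proof}

This also proves (iii), except for the uniqueness of the minimizer.

\begin{proof}[Proof of Corollary \ref{cor}]
Fix a time $\ell$. Paths that stay within distance $r$ of their starting point see the same noise law on $M_n$ as on $X$, once $n$ is large. By \eqref{hk}, \eqref{strip} and the second moment bound, removing the other paths changes $\E\log|\delta_xZ_\ell|$ by an amount that vanishes as $r\to\infty$, uniformly in $x$. So on $M_n$ this expectation is at least $f(\ell)-C$. By Jensen's inequality, $\E\log|u^{(n)}_t|$ gains at least this much in each time step $\ell$.

For the upper bound, use the images of the cells in $M_n$. The same truncation and \eqref{mult} give $\E\|\nu Z_{\ell+1}\|_\zeta^\zeta\leq(Cb_\zeta(\ell)+o_n(1))\|\nu\|_\zeta^\zeta$ on $M_n$. Iterate this, use $|\nu|\leq\|\nu\|_\zeta$, and let $n\to\infty$ and then $\ell\to\infty$. The two bounds tend to $F$ and $\Lambda(\zeta)/\zeta=F$.
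\end{proof}

\begin{remark}\label{rem:bc}
Splitting the noise into two independent parts and using Jensen's inequality shows that $F$ is nonincreasing in $\beta$. The heat kernel of $X$ decays exponentially in time, so Khasminskii's lemma bounds $\E|u_t|^2$ for small $\beta$, and then $F=0$. For large $\beta$, let $\eta$ be the integral of $\xi$ over $[0,1]\times B(o,r+1)$. By the Cameron--Martin formula,
\[
\E\big[|v_1|;\eta\leq\sqrt\beta\big]\leq\mathbf P_{m_e}(Y\text{ leaves }B(o,r)\text{ by time }1)+\P\big(\eta\leq\sqrt\beta-c\beta\big).
\]
So $|v_1|\to0$ in probability as $\beta\to\infty$, and $b_{1/2}(1)\to0$ by dominated convergence. The upper constants in \eqref{mult} do not depend on $\beta$. Hence $\Lambda(1/2)<0$, and $F<0$, for large $\beta$.
\end{remark}

\subsection{Some estimates on the cell masses}
Let $\cU_p(\nu)=\sum_g(1+|g|)^{-D-1}\nu(Q_g)^p$.

\begin{lemma}\label{stop}
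For every bounded, integer valued stopping time $\tau$,
\[
\E\Big[e^{-\Lambda(p)\tau}\big(\cU_p(v_\tau)+\|v_\tau\|_\infty^p\big)\Big]\leq C,
\]
with $C$ independent of $\tau$. Moreover, with $D_1=2D+2$,
\begin{equation}\label{poly}
\E\|\nu Z_t\|_p^p\leq C(1+t)^{D_1}e^{\Lambda(p)t}\|\nu\|_p^p .
\end{equation}
\end{lemma}

\begin{proof}
Lemmas \ref{glue} and \ref{rd}(ii) give
\[
\E\|\nu Z_{t+1}\|_p^p\geq c\,b_p(t)\Big(\|\nu\|_\infty^p+\sup_r\,(1+r)^{-D}\sum_{g\in\Gamma_r}\nu(Q_g)^p\Big).
\]
The supremum is at least $c\,\cU_p(\nu)$. Let $\pi_s$ be the part of the expectation in the statement coming from $\{\tau=s\}$, and let $\bar b(t)=e^{-\Lambda(p)t}b_p(t)$. Conditioning on $\cF_\tau$ gives, for large $t$,
\[
\bar b(t)\geq c\sum_s\pi_s\,\bar b(t-s-1).
\]
If $c\sum_s\pi_s>1$, then $\bar b$ grows exponentially, contrary to the definition of $\Lambda$. For \eqref{poly}, take $\tau$ constant and use \eqref{trunc} and \eqref{mult}.
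\end{proof}

\begin{lemma}\label{infl}
Let $p<q\leq\min(2p,1)$ and $D_2=3D_1+1$. Then
\[
\E\|v_t\|_p^q\leq C(1+t)^{D_2}\exp\Big(t\max\Big\{\frac qp\Lambda(p),\Lambda(q)\Big\}\Big).
\]
\end{lemma}

\begin{proof}
Let $N=\|v_t\|_p^p$. The Malliavin derivative $D_{s,z}v_t(Q_g)$ is at most $CA_g$, where $A_g=(v_s\1_{B(z,1)})Z_{s,t}(Q_g)\leq v_t(Q_g)$. Hence $0\leq D_{s,z}N\leq C\sum_gA_g^p$. By \eqref{poly},
\[
\E[D_{s,z}N\mid\cF_s]\leq C(1+t)^{D_1}e^{\Lambda(p)(t-s)}\sum_{x:\,Q_x\cap B(z,1)\neq\emptyset}v_s(Q_x)^p .
\]
We apply the Clark--Ocone formula and the Burkholder--Davis--Gundy inequality with exponent $q/p\leq2$. Subadditivity of the power $q/2p$ gives
\[
\E|N-\E N|^{q/p}\leq C(1+t)^{2D_1}\sum_{0\leq j<t}e^{\frac qp\Lambda(p)(t-j)}\sum_x\E\Big(\int_j^{j+1}v_s(Q_x)^{2p}ds\Big)^{q/2p}.
\]
For $s\in[j,j+1]$ the second moment bound gives
\[
\E[v_s(Q_x)^{2p}\mid\cF_j]\leq C\Big(\sum_ye^{-c|y^{-1}x|^2}v_j(Q_y)\Big)^{2p}.
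\]
By Jensen's inequality and $q\leq1$, the sum over $x$ is at most $Cb_q(j)$. Now apply \eqref{poly} to $b_q(j)$ and to $\E N$.
\end{proof}

\subsection{Spikes and uniqueness of the minimizer}
From now on $F<0$, so that $\zeta<1$. We write $\bar v_t=e^{-Ft}v_t$.

Fix $a>0$ and an integer $\ell$. Let $v_\ell^{\rm loc}$ be $v_\ell$ restricted to the paths that stay in $B(o,\ell^2)$. A \emph{spike at $g$} is the event $\cI_g$ obtained by translating $\{\|v^{\rm loc}_\ell\|_\infty\geq e^{(F+a)\ell}\}$ by $g$ in space and by $1$ in time. Let $\mathsf p=\P(\cI_e)$.

\begin{lemma}\label{spike}
For every $q>\zeta$ there is $a>0$ such that $e^{-qa\ell}\leq\mathsf p\leq Ce^{-\zeta a\ell}$ for all large $\ell$. Moreover, for $p\in(0,1]$, any finite measure $\nu$ and any finite $S\subset\Gamma$,
\begin{equation}\label{plant}
\E\Big[\|\nu Z_{\ell+1}\|_\infty^p;\bigcup_{g\in S}\cI_g\Big]\geq\frac{c\,e^{p(F+a)\ell}\,\mathsf p}{\ell^{2D}+|S|\mathsf p}\sum_{g\in S}\nu(Q_g)^p .
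\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta<q<\min(2\zeta,1)$ and $\psi(q)=\Lambda(q)-qF>0$. From $\|v_t\|_q^q\leq\|v_t\|_\infty^{q-\zeta}\|v_t\|_\zeta^\zeta$ and H\"older's inequality,
\[
b_q(t)\leq\big(\E\|v_t\|_\infty^q\big)^{1-\zeta/q}\big(\E\|v_t\|_\zeta^q\big)^{\zeta/q}.
\]
Lemma \ref{infl} gives $\E\|v_t\|_\zeta^q\leq e^{\Lambda(q)t+o(t)}$. Therefore $t^{-1}\log\E\|\bar v_t\|_\infty^q\to\psi(q)$ on this whole interval of exponents.

Decreasing the given $q$, we may assume that it lies in this interval and that $\psi$ is differentiable at $q$. Under the law tilted by $\|\bar v_t\|_\infty^q$, Chernoff's bound shows that $t^{-1}\log\|\bar v_t\|_\infty\to\psi'(q)>0$ in probability. So for $a$ slightly below $\psi'(q)$ and large $\ell$,
\[
\P\big(\|\bar v_\ell\|_\infty\geq2e^{a\ell}\big)\geq2e^{-qa\ell}.
\]
Since $\E|v_\ell-v^{\rm loc}_\ell|\leq Ce^{-c\ell^3}$, the lower bound on $\mathsf p$ follows. The upper bound follows from Lemma \ref{stop} with $p=\zeta$.

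For \eqref{plant}, use the noise in $[1,\ell+1]$ to select the spike in $S$ with the largest $\nu(Q_g)$, together with the cell of its peak. By Lemma \ref{glue}, the left side is at least $c\,e^{p(F+a)\ell}\,\E\max_{g\in S}\nu(Q_g)^p\1_{\cI_g}$. Apply Lemma \ref{rd}(i) with $r=\ell^2+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(iii)]
Suppose that $\Lambda(p_1)=p_1F$ for some $p_1<\zeta$. By convexity $\Lambda(p)=pF$ on $[p_1,\zeta]$, and we may assume $p_1\geq\zeta/2$. We will contradict Lemma \ref{stop} by planting a spike at one of many possible times. Set
\[
K_1=\frac{2(D_1+1)}{\zeta-p_1},\qquad\eta=\min\Big\{\frac{\zeta-p_1}2,\frac1{4K_1}\Big\},\qquad p=\zeta-\eta,\qquad K_2=\frac{D_2+1}\eta .
\]

\emph{Step 1}: Let $n$ be large and $t\leq n$. Define $S_t=\{g:\bar v_t(Q_g)\geq n^{-K_1}\}$ if $\|\bar v_t\|_p\leq n^{K_2}$, and $S_t=\emptyset$ otherwise. By \eqref{fek}, $\E\|\bar v_t\|_p^p\geq c$. The cells of mass below $n^{-K_1}$ contribute at most $Cn^{D_1-K_1(p-p_1)}\leq C/n$ to this expectation, by \eqref{poly} at $p_1$. The event $\|\bar v_t\|_p>n^{K_2}$ contributes at most $Cn^{D_2-K_2\eta}=C/n$, by Lemma \ref{infl} with $q=\zeta$. Hence $N_t=\sum_{g\in S_t}\bar v_t(Q_g)^\zeta$ satisfies
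\[
\E N_t\geq cn^{-K_1\eta}\geq cn^{-1/4},\qquad N_t\leq n^{K_2},\qquad|S_t|\leq n^{K_1+K_2}.
\]

\emph{Step 2}: Let $K=K_1+2K_2+2$. Take the spikes of Lemma \ref{spike} with $q=\zeta(1+1/(4K))$ and large $\ell$, and let $n=\lfloor e^{\zeta a\ell/K}\rfloor$. Then
\[
\mathsf p\leq Cn^{-K},\qquad e^{\zeta a\ell}\mathsf p\geq cn^{-1/4},\qquad\ell\leq C\log n .
\]
Let $\sigma$ be the first multiple $t\leq n$ of $\ell+1$ such that the noise shifted by time $t$ has a spike in $S_t$. Put $\sigma=\infty$ if there is none. Then
\[
\P(\sigma<\infty)\leq n^{1+K_1+K_2}\mathsf p\leq Cn^{-K_2-1},\qquad\text{so}\qquad\E[N_t;\sigma\geq t]\geq cn^{-1/4}.
\]
The event $\{\sigma\geq t\}$ belongs to $\cF_t$, and $\tau=\min(\sigma,n)+\ell+1$ is a stopping time. By \eqref{plant},
\[
\E\|\bar v_\tau\|_\infty^\zeta\geq\sum_t\E\big[\|\bar v_{t+\ell+1}\|_\infty^\zeta;\sigma=t\big]\geq\frac n{\ell+1}\cdot\frac{cn^{-1/2}}{\ell^{2D}+1}.
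\]
This tends to infinity with $\ell$, which contradicts Lemma \ref{stop}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
In this section $X=\HH^d$ and $F<0$. We write $\langle\cdot\rangle$ for the average under the polymer measure $|u_t|^{-1}e^{H_{0,t}(Y)}\mathbf P_\mu(dY)$. Independent samples from it are denoted $Y^1,Y^2,\dots$, and $\E$ includes the average over these samples.

\subsection{Typical times}
Let $\cM_p(t)=z_p(t)e^{-pf(t)}$.

\begin{lemma}\label{mom}
For $p<\zeta$, the upper density of $\{t\in\N:\cM_p(t)>K\}$ tends to $0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
For a large integer $s$ let
\[
\delta_s(t)=\log z_p(t+s+1)-\log z_p(t)-pF(s+1).
\]
Since $\gamma(p)=pF$, the Ces\`aro mean of $\delta_s$ is zero, and \eqref{mult} gives $\delta_s(t)\geq-o(s)$ uniformly in $t$. If $R_p(t)\leq1/|\Gamma_{s^2}|$, then Lemma \ref{gap} gives $\delta_s(t)\geq(\Lambda(p)-pF)s-o(s)$. We know that $\Lambda(p)>pF$ by Theorem \ref{thm1}(iii). So the upper density of these $t$ tends to $0$ as $s\to\infty$.

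For the other $t$, the Paley--Zygmund inequality gives $\P(|v_t|^{p/2}\geq z_{p/2}(t)/2)\geq1/(4|\Gamma_{s^2}|)$. The upper tail bound of Theorem \ref{thm1}(i) for $v_t$ then gives $z_{p/2}(t)\leq C_se^{pf(t)/2}$. Hence $\cM_p(t)\leq C_s$.
\end{proof}

The next lemma says that there cannot be too many small peaks, because one of them would soon carry a spike.

\begin{lemma}\label{pop}
For every $q\in(\zeta,1)$ there is $p<\zeta$ such that, for all $t$,
\[
\E\log^+\big(\|u_t\|_qe^{-f(t)}\big)\leq C+C\log^+\cM_p(t).
\]
\end{lemma}

\begin{proof}
Fix $\zeta<q_1<q_2<q$, and take $a$ from Lemma \ref{spike} for $q_1$. Choose $p<\zeta$ with $\Lambda(p)/p-F<\frac a2(1-q_1/q_2)$. For a large integer $y$, let $E_y$ be the event that at least $e^{q_2y}$ cells have $u_t(Q_g)\geq e^{f(t)-y}$. Let $\ell=\lfloor q_2y/(q_1a)\rfloor$.

On $E_y$ these cells form a set $S$ with $|S|\mathsf p\geq1$. So \eqref{plant} gives
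\[
\E|u_{t+\ell+1}|^p\geq c\ell^{-2D}e^{p(f(t)-y+(F+a)\ell)}\P(E_y).
\]
By \eqref{mult}, \eqref{init} and \eqref{poly}, the left side is at most $C\ell^{D_1}e^{\Lambda(p)\ell+pf(t)}\cM_p(t)$. Since $a\ell-y\geq(1-q_1/q_2)a\ell-C$, we get $\P(E_y)\leq C\cM_p(t)e^{-cy}$.

Suppose that no $E_y$ with $y\geq y_0$ occurs and that $|u_t|\leq e^{f(t)+y_0}$. Summing over levels then gives $\|u_t\|_q^q\leq Ce^{qf(t)+2y_0}$. With Theorem \ref{thm1}(i), this proves the lemma.
\end{proof}

Fix $p_i\uparrow\zeta$.

\begin{definition}
A sequence of integers $t_j\to\infty$ is \emph{typical} if there are integers $k_i$, with $k_{i+1}\geq4k_i$ and $k_i$ divisible by $i!$, such that $\cM_{p_i}(t_j)\leq k_i$ and $\cM_{p_i}(t_j-k_i)\leq k_i$ whenever $i\leq j$.
\end{definition}

If sets $\mathcal B_j\subset\N$ all have upper density at least $\eps>0$, then there is a typical sequence with $t_j\in\mathcal B_j$. Indeed, by Lemma \ref{mom} we can take $k_i$ so large that $\{\cM_{p_i}>k_i\}$ has upper density at most $2^{-i-2}\eps$.

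Note that $\cM_p^{1/p}$ increases with $p$. So along a typical sequence, for $p<\zeta<q<1$ and all large $i$,
\begin{equation}\label{typ}
\begin{gathered}
\sup_j\E\big(|u_{t_j}|e^{-f(t_j)}\big)^p<\infty,\qquad\sup_j\E\log\|\rho_{t_j}\|_q<\infty,\\
\E\log\|u_{t_j-k_i}\|_q\leq f(t_j-k_i)+C\log k_i\qquad(j\geq i).
\end{gathered}
\end{equation}

\subsection{Escape at positive speed}
Let $\alpha=(d-1)/2$. For a boundary point $\omega$, let $\mathsf b_\omega$ be the Busemann function that vanishes at $o$ and decreases towards $\omega$. Put $e_\omega=e^{-\alpha\mathsf b_\omega}$, so that $e_\omega(gx)=e_\omega(go)e_{g^{-1}\omega}(x)$. The average $\Xi=\int e_\omega\,d\omega$ over the visual measure from $o$ is a spherical function \cite{Hel84}. It is radial, $|\nabla\log\Xi|\leq\alpha$, and $\Xi(go)\leq C(1+|g|)e^{-\alpha|g|}$. Define
\[
\cW_p(\nu)=\sum_g\Xi(go)\nu(Q_g)^p,\qquad w_p(t)=\E\,\cW_p(v_t).
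\]

We claim that, for every $\omega$ and $\nu$,
\begin{equation}\label{bus}
\E\sum_ge_\omega(go)\,\nu Z_{t+1}(Q_g)^p\leq Cw_p(t)\sum_ge_\omega(go)\nu(Q_g)^p .
\end{equation}
By Lemma \ref{glue} and the identity for $e_\omega(gx)$, it suffices to bound $\sum_ge_\omega(go)\E v_t(Q_g)^p$ by $Cw_p(t)$ for all $\omega$. Let $r_0$ be the diameter of $Q$, and let $\tilde m$ be the volume on $B(o,r_0)$. This sum is at most
\[
C\int e_\omega(y)\,\E\big[\tilde mZ_t(B(y,r_0))^p\big]\,m(dy).
\]
By rotation invariance the integral does not depend on $\omega$, so $e_\omega$ may be replaced by $\Xi$. Covering each ball by boundedly many cells then bounds it by $Cw_p(t)$. This proves \eqref{bus}.

Averaging \eqref{bus} over $\omega$ gives $\E\,\cW_p(\nu Z_{t+1})\leq Cw_p(t)\cW_p(\nu)$. So $\Lambda^*(p)=\lim t^{-1}\log w_p(t)$ exists, and it is convex in $p$.

\begin{proposition}\label{speed}
$\Lambda^*(\zeta)<\Lambda(\zeta)$.
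\end{proposition}

\begin{proof}
We drop the index $\zeta$ from $\cU$, $\cW$ and $w$.

\emph{Step 1}: For each $L>1$ there is $c_L>0$ such that, whenever $\cU(\nu)\leq L\cW(\nu)$, the measure $\nu'=e^{-2F}\nu Z_2$ satisfies
\begin{equation}\label{trig}
\E\big[\cU(\nu');\ \cU(\nu')\geq L\cW(\nu')\big]\geq c_L\cW(\nu).
\end{equation}
To see this, normalize $\cW(\nu)=1$. Choose $r$ with $\Xi(go)\leq(2L)^{-1}(1+|g|)^{-D-1}$ for $|g|>r$. The cells outside $\Gamma_r$ contribute at most $1/2$ to $\cW(\nu)$. So some cell in $\Gamma_r$ has $\nu$-mass bounded below in terms of $L$. Also $\cW(\nu')\leq\cW^{\rm in}+\cU(\nu')/(2L)$, where $\cW^{\rm in}$ is the contribution of $\Gamma_r$.

Subtract a constant $K$ from $\xi$ on $[1,2]\times B(o,r+r_0+2)$. Paths that stay outside $B(o,r+r_0+3)$ during $[1,2]$ are not affected. By \eqref{strip}, we therefore have $\cU(\nu')\geq c_1$ with probability at least $1/2$, where $c_1>0$ depends only on $L$.

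On the other hand, the weight of every path ending in a cell of $\Gamma_r$ tends to zero as $K\to\infty$. By Jensen's inequality, \eqref{hk} and dominated convergence,
\[
\E\,\cW^{\rm in}\leq\sum_x\eps_K(x)\,\nu(Q_x)^\zeta,\qquad\text{where }\eps_K(x)\leq C_Le^{-c|x|^2}\text{ and }\lim_{K\to\infty}\eps_K(x)=0 .
\]
Since $\cU(\nu)\leq L$, this tends to zero uniformly in $\nu$. So for some $K=K(L)$, with probability at least $1/4$ for the shifted noise, $\cU(\nu')\geq\max(c_1,L\cW(\nu'))$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give \eqref{trig}.

\emph{Step 2}: Let $\sigma$ be the first even time at which $\cU(\bar v_\sigma)\geq L\cW(\bar v_\sigma)$. By \eqref{trig} and Lemma \ref{stop},
\[
c_L\sum_{j\geq0}\E[\cW(\bar v_{2j});\sigma>2j]\leq\E[\cU(\bar v_\sigma);\sigma<\infty]\leq C_0,
\]
with $C_0$ independent of $L$. So for some $n$, the stopping time $\tau=\min(\sigma,2n)$ satisfies $\E\,\cW(\bar v_\tau)\leq2C_0/L$. Let $\bar w(t)=e^{-\zeta Ft}w(t)$. Conditioning on $\cF_\tau$ gives, for $t>2n+1$,
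\[
\bar w(t)\leq C\sum_{s\leq2n}\E[\cW(\bar v_s);\tau=s]\,\bar w(t-s-1),
\]
with $C$ independent of $L$. If $L>2CC_0$, then $\bar w$ decays exponentially.
\end{proof}

\subsection{Following the geodesic}
Let $\cT^A_k(x)$ be the $A$-neighborhood of the part of the geodesic segment $[o,x]$ that lies within distance $Ak$ of $x$. Its volume is at most $C_Ak$.

\begin{proposition}\label{track}
Along a typical sequence, writing $t=t_j$ and $k=k_i$,
\[
\lim_{A\to\infty}\limsup_{i\to\infty}\limsup_{j\to\infty}\ \E\,\frac1k\int_{t-k}^t\1\big\{Y_s\notin\cT_k^A(Y_t)\big\}\,ds=0 .
\]
\end{proposition}

\begin{proof}
For a functional $J$ of the path on $[t-k,t]$, let $Z[J]=\mathbf E_\mu e^{H_{0,t}+J}$. Jensen's inequality gives
\begin{equation}\label{jen}
\E\langle J\rangle\leq\E\log Z[J]-f(t).
\end{equation}

\emph{Step 1}: Take for $J$ a small multiple of the sum of the squared diameters of $Y$ over the unit time intervals in $[t-k,t]$. By \eqref{hk}, $\E[Z[J]\mid\cF_{t-k}]\leq e^{Ck}|u_{t-k}|$. Also $f(t)\geq f(t-k)-Ck$. Hence
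\begin{equation}\label{osc}
\E\sum_{s=t-k}^{t-1}\big(\operatorname{diam}Y_{[s,s+1]}\big)^2\leq Ck .
\end{equation}

\emph{Step 2}: By Proposition \ref{speed} and continuity, there is $\kappa>0$ with $\Lambda^*(q)+\alpha\kappa\leq\Lambda(q)$ for all $q>\zeta$ close to $\zeta$. Cut $[t-k,t]$ into $N=k/\ell$ blocks of length $\ell$. Let $\Delta_n$ be the increment of $\dd(o,Y_s)$ over block $n$, and take $J=\frac\alpha q\sum_n(\kappa\ell-\Delta_n)^+$.

Suppose that the path goes from $Q_x$ to $Q_y$ in block $n$. Let $\omega$ be the end of the ray from $xo$ through $o$. Then $\mathsf b_\omega(xo)=|x|$ and $\mathsf b_\omega(yo)\leq|y|$, so
\[
e^{\alpha(\kappa\ell-\Delta_n)^+}\leq1+Ce^{\alpha\kappa\ell}\,e_\omega(yo)/e_\omega(xo).
\]
By \eqref{mult} and \eqref{bus}, each weighted block multiplies the expectation of $\|\cdot\|_q^q$ by at most
\[
Cb_q(\ell-1)+Ce^{\alpha\kappa\ell}w_q(\ell-1)\leq e^{\Lambda(q)\ell+o(\ell)}.
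\]
Therefore $\E\log Z[J]\leq\E\log\|u_{t-k}\|_q+k(\Lambda(q)/q+o_\ell(1))$. By \eqref{fsuper}, \eqref{typ} and \eqref{jen},
\[
\E\langle J\rangle\leq k\big(\Lambda(q)/q-F+o_\ell(1)+o_k(1)\big).
\]
Given $\eps>0$, choose $q$ close to $\zeta$ and then $\ell$ large. For all large $i$ and $j\geq i$ we obtain
\begin{equation}\label{slow}
\E\sum_{n=1}^N(\kappa\ell-\Delta_n)^+\leq\eps\kappa\ell N .
\end{equation}

\emph{Step 3}: Let $\delta_n$ be the diameter of the path in block $n$. Call an index $n<N$ regular if, for all $1\leq l\leq N-n$,
\[
\Delta_{n+1}+\dots+\Delta_{n+l}\geq\kappa\ell l/2,\qquad\delta_{n+l}\leq L+\kappa\ell l/4 .
\]
By the one-sided maximal inequality, the first condition fails for at most $\frac2{\kappa\ell}\sum_n(\kappa\ell-\Delta_n)^+$ indices. The second fails for at most $\frac4{\kappa\ell L}\sum_n\delta_n^2$ indices. By \eqref{osc} and \eqref{slow}, the expected fraction of irregular indices is at most $3\eps$ if $L$ is large.

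Let $n$ be regular, and put $x_l=Y_{t-k+(n+l)\ell}$ and $r_l=\dd(o,x_l)$. By the hyperbolic law of cosines, the angle at $o$ between $x_{l-1}$ and $x_l$ is at most
\[
C\exp\Big(\tfrac12\big(\dd(x_{l-1},x_l)-r_{l-1}-r_l\big)\Big)\leq C_{\ell,L}\,e^{-r_0-3\kappa\ell l/8}.
\]
Summing over $l$, the angle between $x_0$ and $Y_t$ is at most $C_{\ell,L}e^{-\dd(o,x_0)}$. Moreover $\dd(o,Y_t)\geq\dd(o,x_0)$. So $x_0$, and with it the whole of block $n+1$, is within distance $C_{\ell,L}$ of $[o,Y_t]$. Finally, by \eqref{osc}, the probability that $\operatorname{diam}Y_{[t-k,t]}>Ak/2$ is at most $C/A$.
\end{proof}

\subsection{Ghirlanda--Guerra identities and the law of the peaks}
Take a typical sequence. After passing to a subsequence, the distances $\dd(Y^a_{t_j},Y^b_{t_j})$, $a,b\geq1$, converge jointly in law to an array $(d_{ab})$ with values in $[0,\infty]$. Write $a\sim b$ if $d_{ab}<\infty$. By the triangle inequality, this defines an exchangeable random partition of $\N$.

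\begin{proposition}\label{crp}
The restriction of $\sim$ to $\{1,\dots,n\}$ has law $\mathsf P_\zeta$ for every $n$.
\end{proposition}

\begin{proof}
We write $t=t_j$.

\emph{Step 1}: The integral $\bar\phi=\int\phi(\dd(x,z))m(dz)$ does not depend on $x$. For parameters $A,i_0,I$ define
\[
h^x(s,z)=\frac1I\sum_{i=i_0+1}^{i_0+I}\frac2{\bar\phi k_i}\,\1_{[t-k_i,\,t-k_i/2]}(s)\,\1_{\cT^{2A+1}_{k_i}(x)}(z).
\]
The time intervals are disjoint, and the tubes have volume at most $C_Ak_i$. Hence $\|h\|^2:=\sup_x\|h^x\|_{L^2}^2\leq C_A/I$. Set
\[
O^{ab}=\iint h^{Y^a_t}(s,z)\,\phi(\dd(Y^b_s,z))\,m(dz)\,ds\in[0,1],\qquad\zeta^a=\beta^{-1}\xi\big(h^{Y^a_t}\big).
\]

If $\dd(x,x')\leq A$, convexity of the distance shows that $\cT_k^{2A+1}(x)$ contains the unit neighborhood of $\cT^A_k(x')$ for $k\geq2$. By Proposition \ref{track}, $\E[1-O^{ab};\dd(Y^a_t,Y^b_t)\leq A]$ is therefore as small as we like if $A$, then $i_0$, and then $j$ are large. This holds uniformly in $I$ and includes the case $a=b$. For fixed parameters, \eqref{osc} shows that $\E[O^{ab};\dd(Y^a_t,Y^b_t)>K]\to0$ as $K\to\infty$, uniformly in $j$.

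We also have $\P(A\leq d_{12}<\infty)\to0$ as $A\to\infty$. By a diagonal argument, we can let the parameters depend on $j$ so that $\|h\|\to0$ and $O^{ab}\to\1\{a\sim b\}$ in law, jointly with the distances.

\emph{Step 2}: Gaussian integration by parts gives $\E(\zeta^1)^2\leq\beta^{-2}\|h\|^2+\E|\zeta^1|$, so the marks $\zeta^a$ are tight. The variable $V=|u_t|e^{-f(t)}$ is tight in $(0,\infty)$ by Theorem \ref{thm1}(i). Pass to a further subsequence along which all these variables converge jointly, and keep the same names for the limits.

Let $0\leq p<\zeta$. Let $\Phi$ be a smooth function of $(O^{ab})_{a,b\leq n}$ and $\zeta^1,\dots,\zeta^n$ with compact support. Differentiating in the direction $h^{Y^1_t}$ multiplies $e^{H_{0,t}(Y^a)}$ by $\beta O^{1a}$, and multiplies $|u_t|$ by $\beta$ times the average of $O^{1,n+1}$ over $Y^{n+1}$. Integration by parts thus gives, before the limit,
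\[
\E\Big[V^p\Phi\Big(\sum_{a\leq n}O^{1a}-(n-p)O^{1,n+1}-\zeta^1\Big)\Big]=O(\|h\|^2).
\]
The error term comes from differentiating $\Phi$ through the marks. By \eqref{typ}, $V^p$ is uniformly integrable, so we can pass to the limit.

Let $\P_p$ be the limit law tilted by $V^p$. Let $\mathcal G_n$ be generated by the partition of $\{1,\dots,n\}$ and the marks $\zeta^1,\dots,\zeta^n$. Let $n_a$ be the size of the block of $a$ in that partition. By exchangeability we have proved
\begin{equation}\label{GG}
\P_p(n+1\sim a\mid\mathcal G_n)=\frac{n_a-\zeta^a}{n-p},\qquad a\leq n .
\end{equation}

\emph{Step 3}: For $n=1$ the right side of \eqref{GG} must lie in $[0,1]$, so $p\leq\zeta^1\leq1$ almost surely. Letting $p\uparrow\zeta$ gives $\zeta^1\geq\zeta$.

Suppose that $\P(\zeta^1\geq\zeta')>0$ for some $\zeta'>\zeta$. By \eqref{GG} with $p=0$, given $\mathcal G_1$, the probability that $1$ is a singleton in $\{1,\dots,n\}$ is
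\[
\prod_{i=1}^{n-1}\Big(1-\frac{1-\zeta^1}i\Big),
\]
which is comparable to $n^{\zeta^1-1}$, uniformly in $\zeta^1\in[\zeta,1]$. Likewise, given $\mathcal G_2$, the probability that both $1$ and $2$ are singletons is at most
\[
\prod_{i=2}^{n-1}\Big(1-\frac{2-\zeta^1-\zeta^2}i\Big)\leq Cn^{\zeta^1+\zeta^2-2}.
\]
Let $S_n$ be the sum of $n^{-\zeta^a}$ over the singletons $a\leq n$ with $\zeta^a\geq\zeta'$. Then $\E S_n\geq c$ and $\E S_n^2\leq C$. By the Paley--Zygmund inequality, with probability at least $c$ there are at least $cn^{\zeta'}$ blocks in $\{1,\dots,n\}$.

Now take $q\in(\zeta,\zeta')$. Given the noise, the expected number of cells occupied by $n$ samples from $\rho_t$ is at most
\[
\sum_g\min\big(1,n\rho_t(Q_g)\big)\leq n^q\|\rho_t\|_q^q,
\]
and $\|\rho_t\|_q$ is tight by \eqref{typ}. Samples in the same cell belong to the same block in the limit. For large $n$ this is a contradiction.

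Hence $\zeta^a=\zeta$ for all $a$. With $p=0$, \eqref{GG} is now the Chinese restaurant rule, which generates $\mathsf P_\zeta$ \cite{Pit06}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\pi_K(t)=\E\,\rho_t^{\otimes2}(\dd\leq K)$, and fix $\eps>0$. We claim that for some $K_0$ the set $\{t\in\N:\pi_{K_0}(t)<1-\zeta-\eps\}$ has upper density less than $\eps$. Otherwise there is a typical sequence with $\pi_j(t_j)<1-\zeta-\eps$. Any limit along it has $\P(d_{12}<\infty)\leq1-\zeta-\eps$, contrary to Proposition \ref{crp}.

Let $K>K_0$. Consider the set of $t\in\N$ with
\[
\pi_{K_0}(t)\geq1-\zeta-\eps\qquad\text{and}\qquad|\mathsf P_{t,K}(\mathcal P)-\mathsf P_\zeta(\mathcal P)|>n^2\eps .
\]
If it had positive upper density, it would contain a typical sequence. A limit along this sequence has $\P(d_{12}\leq K_0)\geq1-\zeta-\eps$, and so $\P(K_0<d_{12}<\infty)\leq\eps$. Proposition \ref{crp} then bounds the upper limit of $|\mathsf P_{t_j,K}(\mathcal P)-\mathsf P_\zeta(\mathcal P)|$ by $\binom n2\eps$, a contradiction.

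The upper Ces\`aro limit in the theorem is therefore at most $(n^2+1)\eps$ for every $K>K_0$.
\end{proof}

\end{document}
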